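# Exotic great circle fibrations of round spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth fibrations of round spheres by great circles whose bases are homeomorphic but not diffeomorphic to $\mathbb{CP}^m$. They exist for a set of $m$ of density one. This disproves Yang's conjecture that every smooth great circle fibration is smoothly equivalent to the Hopf fibration. It also gives a negative answer, in the smooth category, to all three parts of the main question in Harrison's *Skew and sphere fibrations*. By contrast, all three answers are positive for nondegenerate line fibrations of $\mathbb R^{2m+1}$, for every $m$.

## 1. Introduction

Harrison [H2, Question 1.1] organises the subject of great sphere fibrations around three questions.

- **(a)** Is every such fibration equivalent to a Hopf fibration?
- **(b)** Can every such fibration be joined to a Hopf fibration by a path of fibrations?
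- **(c)** Does the space of fibrations deformation retract to the Hopf fibrations?

He asks the same for fibrations of $\mathbb R^n$ by pairwise skew affine $k$-planes, which include the central projections of great sphere fibrations. In this paper fibrations are smooth and have oriented fibres. Equivalence means fibre-preserving diffeomorphism, and spaces of fibrations carry the weak $C^\infty$ topology.

**Previous results for spheres.** Gluck and Warner [GW] answered all three questions positively for $S^3$. Gluck, Warner and Yang [GWY] proved topological equivalence for fibrations of $S^7$ by great 3-spheres and of $S^{15}$ by great 7-spheres.

For circles, a positive answer to (a) is Yang's conjecture. The published proofs, in [Y] and in the journal version of [M], are known to be flawed. The corrected version of [M] proves the conjecture under an additional hypothesis. It leaves open whether that hypothesis always holds, and records that the topology of the space of fibrations is unknown. Cahn, Gluck and Nuchi [CGN] call (c) the best unsolved problem on great circle fibrations. See [Yu] for a recent attempt to extend [GW].

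**Previous results for Euclidean space.** Harrison answered all three questions positively for skew fibrations of $\mathbb R^3$ [H1], and proved (a) for $(k,n)=(3,7),(7,15)$ [H2, Corollary 1.4].

**New results.**

**Theorem A.** *Let $p\ge5$ be prime. For all sufficiently large $m$ such that*
$$m\equiv -i \pmod{p^2-1}\quad\text{for some } 3\le i\le p,$$
*the sphere $S^{2m+1}$ has $(p+1)/2$ smooth great circle fibrations whose bases are homeomorphic to $\mathbb{CP}^m$ and pairwise non-diffeomorphic.*

**Theorem B.** *For every $C$, the set of $m$ for which $S^{2m+1}$ has at least $C$ great circle fibrations with pairwise non-diffeomorphic bases has natural density one. For these $m$, the space of great circle fibrations has at least $C$ components. In particular, (a), (b) and (c) all fail for almost every $m$.*

A line fibration of Euclidean space with unit tangent field $V$ is *nondegenerate* if $\ker DV=\mathbb RV$ everywhere [H2].

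**Theorem C.**

1. *For all $k<n$, any two smooth fibrations of $\mathbb R^n$ by affine $k$-planes, skew or not, are equivalent.*
2. *For every $m$, the space of nondegenerate line fibrations of $\mathbb R^{2m+1}$ deformation retracts to the central projections of Hopf fibrations.*

We do not make "sufficiently large" explicit, and we decide nothing for small spheres such as $S^5$. Our examples are topologically equivalent to the Hopf fibration, so the questions for merely continuous fibrations remain open.

**Method and credit.** The main new step is Theorem 2.1, which converts bundles of discs into great circle fibrations. It is a nonlinear version of the passage from polynomial to linear clutching functions in Atiyah and Bott's proof of periodicity [AB].

This step costs many dimensions. We therefore need one finite complex of diffeomorphisms of a fixed disc that produces exotic spheres of arbitrarily large dimension. Section 3 obtains it from Smith's $\beta$-family. Producing such families by composition follows Burghelea–Lashof [BL1] and Crowley–Schick [CS].

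Exotic smoothings of $\mathbb{CP}^m$ are not themselves new. See [BB], and [HKX], where they are shown to exist for a set of $m$ of density one. What is new is their realisation by great circles.

Maps and homotopies in the homotopy-theoretic arguments are pointed, and a subscript $(p)$ denotes localisation.

## 2. From disc bundles to great circle fibrations

Fix $j\ge1$. Let $X=\mathbb{CP}^j$, and let $q:\mathbb{RP}^{2j+1}\to X$ be the projection. Let $P\to X$ be the tautological bundle, with fibres $P_b\subset\mathbb C^{j+1}$. For $m=j+l$, taking graphs identifies
$$H=\operatorname{Hom}_{\mathbb C}(P,\mathbb C^l)\quad\text{with}\quad \mathbb{CP}^m\setminus\mathbb P(0\oplus\mathbb C^l).$$

Let $\mathcal D_d$ be the group of diffeomorphisms of $\mathbb R^d$ supported in $(-1,1)^d$. Suppose we have a real vector bundle $Y\to X$ and an isomorphism
$$I:W=Y\oplus\mathbb R^d\longrightarrow H.$$
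A map $\gamma$ from the Thom space $\operatorname{Th}(Y)$ to $B\mathcal D_d$ classifies a smooth $\mathbb R^d$-bundle $\mathcal W\to Y$, identified with $W$ outside compact sets. Replacing $H\cong W$ by $\mathcal W$ in $\mathbb{CP}^m$ gives a closed smooth manifold $M(\gamma)$.

**Theorem 2.1.** *Let $K$ be a finite connected complex, and let $g:X\wedge K\to B\mathcal D_d$ be a map such that $g\circ(q\wedge1)$ is null-homotopic. For each sufficiently large $l$ there are $Y$ and $I$ as above with the following property. For every $\psi:\operatorname{Th}(Y)\to K$, put*
$$\gamma_\psi(y)=g(b\wedge\psi(y)),\qquad y\in Y_b.$$
*Then $M(\gamma_\psi)$ is the base of a smooth great circle fibration of $S^{2m+1}$.*

We first need a linear lemma. For real vector bundles $W,T$ over $X$, a *pencil* is a bundle map $A:W\to\operatorname{Hom}_{\mathbb R}(P,T)$ such that
$$A_u:W_b\to T_b,\qquad A_u(w)=A(w)u,$$
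is invertible for every nonzero $u\in P_b$. We call it *complex* if it is an isomorphism onto $\operatorname{Hom}_{\mathbb C}(P,T)$ for some complex structure on $T$.

**Lemma 2.2.** *Every pencil is smoothly homotopic, through pencils, to a complex one.*

*Proof.* Work over a point $b$, and choose $0\ne u\in P_b$. A pencil is determined by the isomorphism $A_u$ and by $B=A_{iu}A_u^{-1}$. The only condition on $B$ is that it has no real eigenvalue. The pencil is complex exactly when $B^2=-1$.

Let $J_B$ be the real operator acting by $i$ on the generalised eigenspaces of $B$ with eigenvalues in the upper half-plane, and by $-i$ on the others (compare [M]). Then
$$B\longmapsto(1-s)B+sJ_B \tag{1}$$
is a deformation retraction of the operators without real eigenvalues onto the complex structures. So the inclusion of the bundle of complex pencils in the bundle of all pencils is a homotopy equivalence on each fibre. Every section can therefore be deformed into the subbundle. ∎

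*Proof of Theorem 2.1.*

**Step 1: a polynomial trivialisation.** Replace $K$ by a homotopy equivalent compact manifold with boundary $Z$, with interior base point $z_0$. The map $g$ classifies a smooth bundle $E\to X\times Z$ with fibre $\mathbb R^d$ and group $\mathcal D_d$, trivialised near $X\times\{z_0\}$. Call a point of $E$ *standard* if it lies over $X\times\{z_0\}$ or outside the cube in its fibre. A standard point has a well-defined coordinate $x\in\mathbb R^d$.

The null-homotopy extends the given trivialisation to a trivialisation of $(q\times1)^*E$, which we may take to be smooth. We obtain diffeomorphisms
$$\phi_u:E_{b,z}\to\mathbb R^d\qquad(u\in P_b,\ |u|=1).$$
They depend smoothly on all variables, satisfy $\phi_{-u}=\phi_u$, and equal $x$ at standard points.

For $\xi\in E_{b,z}$, truncate the Fourier series of the even function $u\mapsto\phi_u(\xi)$ at degree $2k$. The result is the restriction of a unique real homogeneous polynomial map $Q_\xi:P_b\to\mathbb R^d$ of degree $2k$. It depends smoothly on $\xi$, and $Q_\xi(v)=|v|^{2k}x$ at standard points.

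The truncations converge in $C^1$, uniformly on the compact closure of the non-standard points. Fix $k\ge1$ so large that
$$\xi\mapsto Q_\xi(u)\ \text{ is a local diffeomorphism }E_{b,z}\to\mathbb R^d \tag{2}$$
for all $b$, $z$ and unit $u\in P_b$. The integer $k$ is independent of $l$ and $\psi$.

**Step 2: a linear model.** Let $S^a$ be the bundle of real homogeneous polynomial maps $P_b\to\mathbb R^d$ of degree $a$. It has rank $(a+1)d$. For $u\in P_b$, let $\ell_u(v)$ be the oriented area of $(u,v)$. This is linear in $u$, and $\ell_u(u)=0$.

For $R>0$, consider the maps
$$S_b^{2k-2}\oplus\mathbb R^d\to S_b^{2k-1},\qquad (y_0,x)\mapsto \partial_u\big(|\cdot|^{2k}x\big)+R\,\ell_u y_0, \tag{3}$$
where $\partial_u$ is the directional derivative. Evaluating the right side at $u$ gives $2k|u|^{2k}x$, by Euler's identity. So (3) is injective for $u\ne0$. The ranks agree, so (3) is a pencil. These pencils are homotopic as $R$ varies. Apply Lemma 2.2 with $R=1$ to obtain a complex structure on $S^{2k-1}$.

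For $l\ge kd+j$, choose a complex bundle $T_1$ and an identification of $S^{2k-1}\oplus T_1$ with the trivial bundle $\mathbb C^l$. Put
$$Y=S^{2k-2}\oplus\operatorname{Hom}_{\mathbb C}(P,T_1).$$
On $W=Y\oplus\mathbb R^d$, define the pencil
$$A^R_u(y_0,y_1,x)=\big(\partial_u(|\cdot|^{2k}x)+R\,\ell_uy_0,\ y_1(u)\big)\in\mathbb C^l.$$
All the $A^R$ are homotopic through pencils to one fixed isomorphism $I:W\to H$.

**Step 3: the nonlinear pencil.** Represent $\psi$ by a smooth map $Y\to Z$ equal to $z_0$ outside a compact set. Then
$$\mathcal W_b=\{(y,\xi): y=(y_0,y_1)\in Y_b,\ \xi\in E_{b,\psi(y)}\}.$$
Define $F:\mathcal W\to\operatorname{Hom}_{\mathbb R}(P,\mathbb C^l)$ over $X$ by
$$F_u(y,\xi)=F(y,\xi)u=\big(\partial_uQ_\xi+R\,\ell_uy_0,\ y_1(u)\big).$$
Outside a compact set $C\subset\mathcal W$, independent of $R$, we have $F=A^R$.

We claim that for large $R$, every $F_u:\mathcal W_b\to\mathbb C^l$ with $|u|=1$ is a local diffeomorphism. Only points of $C$ need checking. A vector $\zeta$ tangent to $\mathcal W_b$ and killed by $dF_u$ satisfies
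$$dy_1(\zeta)=0,\qquad \ell_u\,dy_0(\zeta)=-R^{-1}\partial_u\,dQ(\zeta),\qquad dQ(\zeta)(u)=0.$$
The third equation follows by evaluating the second at $u$.

Suppose there were unit solutions for a sequence $R\to\infty$. By compactness, a subsequence would converge to a unit vector $\zeta$ with $dy(\zeta)=0$ and $dQ(\zeta)(u)=0$ for some unit $u$. The first condition says that $\zeta$ is tangent to $E_{b,\psi(y)}$. The second then contradicts (2). This proves the claim. Fix such an $R$.

**Step 4: correction at infinity.** Let $A(s)$, $0\le s\le1$, be a smooth homotopy of pencils from $A^R$ to $I$. Give $W$ a metric, and choose $r_0$ such that $\{|w|\ge r_0\}$ lies in the part of $W$ identified with $\mathcal W\setminus C$.

For any $\varepsilon>0$ there is a smooth function $\chi:(0,\infty)\to[0,1]$ that vanishes for $r\le2r_0$, equals $1$ for large $r$, and satisfies $|r\chi'(r)|\le\varepsilon$. This is the standard logarithmic cut-off. Redefine
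$$F(w)=A(\chi(|w|))\,w\qquad\text{for }|w|\ge r_0.$$
In this region $dF_u$ differs from $A(\chi(|w|))_u$ by an operator of norm at most $\varepsilon\max\|\partial_sA(s)_u\|$. The $A(s)_u$ with $|u|=1$ form a compact family of isomorphisms. So for small $\varepsilon$, each $F_u$ is still a local diffeomorphism.

Now $F=I$ outside a compact set. Hence each $F_u$ is proper, and so is a covering of $\mathbb C^l$. Since $\mathcal W_b$ is connected, $F_u$ is a diffeomorphism. By linearity in $u$, this holds for every $u\ne0$.

**Step 5: the fibration.** It follows that $(w,u)\mapsto(u,F(w)u)$ is a diffeomorphism
$$\{(w,u):b\in X,\ w\in\mathcal W_b,\ 0\ne u\in P_b\}\longrightarrow(\mathbb C^{j+1}\setminus0)\times\mathbb C^l.$$
Compose its inverse with the projection to $\mathcal W$. This gives a submersion whose fibre over $w$ is the graph of $F(w)$, a real 2-plane, with the origin removed.

Since $F=I$ outside a compact set, this submersion is the Hopf projection on $\{(u,v):|v|>c|u|>0\}$ for some constant $c$. It therefore extends, by the Hopf projection, to a surjective submersion $\mathbb C^{m+1}\setminus0\to M(\gamma_\psi)$ whose fibres are punctured 2-planes. Its restriction to $S^{2m+1}$ is a submersion with great circles as fibres. By Ehresmann's theorem it is a fibre bundle. The complex orientations of the $P_b$ and of the Hopf fibres orient the circles consistently. ∎

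## 3. A periodic family in a fixed diffeomorphism group

Let $\Theta_n$ be the group of homotopy $n$-spheres. Regarding parameters as extra coordinates defines the Gromoll map
$$\lambda:\pi_{i+1}B\mathcal D_d=\pi_i\mathcal D_d\to\pi_{i-1}\mathcal D_{d+1}\to\dots\to\pi_0\mathcal D_{d+i}=\Theta_{d+i+1}\qquad(d\ge5).$$
We use four published results.

**(F1)** There is a map $\mu:\mathcal D_d\to\Omega^{d+1}(PL/O)$ that induces $\lambda$, up to sign, on homotopy groups ([BL1]; [CS, §2.1]).

**(F2)** Let $\mathcal C_d$ be the group of concordances of $[-1,1]^d$. The stabilisation map $\mathcal C_{d-1}\to\mathcal C_d$ is $k$-connected if $d-1\ge\max(2k+7,3k+4)$ [I].

**(F3)** For odd $p$, $(G/PL)_{(p)}\simeq BO_{(p)}$ (Sullivan; see [MM]).

**(F4)** Let $p\ge5$. The spectrum $V(1)$ has cells in dimensions $0,1,2p-1,2p$ and has trivial $K$-theory. There is a map $v:\Sigma^{2p^2-2}V(1)\to V(1)$. For $t\ge1$, composing $v^t$ with the inclusion of the bottom cell and the projection to the top cell gives
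$$\beta_t\in\pi^s_{2n_t},\qquad n_t=(p^2-1)t-p.$$
This element has order $p$ and Adams–Novikov filtration exactly $2$ ([S], [MRW]).

The next lemma is a weak form of the odd-primary splitting of Burghelea and Lashof [BL2]. We give a direct proof.

**Lemma 3.1.** *Let $p$ be odd and let $L$ be a finite connected complex. For all sufficiently large $d$, the map*
$$\mu_*:[\Sigma^2L,\mathcal D_d]_{(p)}\to[\Sigma^2L,\Omega^{d+1}(PL/O)]_{(p)}$$
*is onto.*

*Proof.* Conjugation by the reflection in one fixed coordinate of $[-1,1]^d$ acts on the fibre sequence $\mathcal D_{d+1}\to\mathcal C_d\to\mathcal D_d$. The connecting homomorphism of this sequence is, up to sign, the first arrow in $\lambda$. Write a superscript $-$ for the $(-1)$-eigenspace after localising at $p$. Taking this eigenspace is exact.

The stabilisation of a concordance is defined by applying it along each radius of the half-disc centred at $(0,1)$ in $[-1,1]\times[0,1]$; see [GKK, §2.2]. The result commutes with the reflection in the new coordinate. By (F2), $(\pi_i\mathcal C_d)^-=0$ for $i\le\dim L+2$ and all large $d$. Hence in this range
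$$(\pi_i\mathcal D_d)^-\cong(\pi_{i-1}\mathcal D_{d+1})^-\cong\dots\cong(\pi_0\mathcal D_{d+i})^-=(\Theta_{d+i+1})_{(p)}.$$
The last equality holds because conjugating the gluing map by a reflection reverses the orientation of a twisted sphere, and orientation reversal is inversion in $\Theta_n$.

By (F1), the natural map
$$[\Sigma^2L',\mathcal D_d]^-\to[\Sigma^2L',\Omega^{d+1}(PL/O)]_{(p)}$$
is therefore bijective when $L'$ is a sphere of dimension at most $\dim L$. Both sides take Puppe sequences to exact sequences. The four lemma, applied as the cells of $L$ are attached, shows that the map is onto for $L'=L$. ∎

For $\theta\in\Theta_n$, let $\eta(\theta)\in\pi_n(G/O)$ be its normal invariant, that is, its image under $PL/O\to G/O$. Let $\bar\beta_t$ be the image of $\beta_t\in\pi_{2n_t}(SG)$ in $\pi_{2n_t}(G/O)$.

**Proposition 3.2.** *Fix a prime $p\ge5$ and an integer $r\ge1$. There are a finite complex $K=\Sigma^rK_0$, an integer $d$ and a map $f:\Sigma^2K\to B\mathcal D_d$ with the following property. For every large $t$ there is $\kappa_t\in\pi_N(K)$, where $N=2n_t-d-2$, such that*
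$$\theta_t=\lambda(f\circ\Sigma^2\kappa_t)\in\Theta_{2n_t}$$
*satisfies $\eta(\theta_t)=u\bar\beta_t$ for some integer $u$ prime to $p$.*

*Proof.* By Freudenthal's theorem, there is a finite complex $K_0$ that represents a suspension of $V(1)$ and on which $v$ is a map of spaces. Let $S^a\to K=\Sigma^rK_0$ be the bottom cell. Choose $t_0$ so large that $d=2n_{t_0}-a-2$ satisfies Lemma 3.1 with $L=\Sigma^{r-1}K_0$.

The map $v^{t_0}$, followed by projection to the top cell, is a stable map $\Sigma^{d+2}K\to S^0$. Equivalently, it is a map of spaces $b:\Sigma^{d+2}K\to SG$. By (F3) and (F4),
$$[\Sigma^{d+2}K,G/PL]_{(p)}=0.$$
So some multiple, prime to $p$, of the image of $b$ in $G/O$ lifts to $PL/O$. By Lemma 3.1, a further such multiple lifts, after taking adjoints, to a map $\Sigma K\to\mathcal D_d$. Let $f$ be the corresponding map to $B\mathcal D_d$.

For $t\ge t_0$, let $\kappa_t$ be the restriction of $v^{t-t_0}$ to the bottom cell. Then $b\circ\Sigma^{d+2}\kappa_t=\pm\beta_t$, and the assertion follows from (F1). ∎

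## 4. Detection on projective space

**Proposition 4.1.** *Let $n=n_t$, and let $c:\mathbb{CP}^n\to S^{2n}$ be the collapse onto the top cell. Then $c^*\bar\beta_t$ has order $p$ in $[\mathbb{CP}^n,G/O]$.*

*Proof.* Suppose that $c^*\bar\beta_t=0$. Then $c^*\beta_t\in[\mathbb{CP}^n,SG]$ comes from $[\mathbb{CP}^n,SO]$. The latter is a finite 2-group, because the even homotopy groups of $SO$ are. Since $\beta_t$ has order $p$, it follows that $c^*\beta_t=0$.

Put $X_i=\Sigma\mathbb{CP}^i$. By the Puppe sequence,
$$\beta_t=\alpha\circ h,$$
where $h:S^{2n}\to X_{n-1}$ is the suspended attaching map and $\alpha\in[X_{n-1},SG]=\{X_{n-1},S^0\}$.

From now on, localise at $p$. The positive-dimensional cells of $X_i$ have odd dimension. So $h$ and all stable maps $X_i\to S^0$ have Adams–Novikov filtration at least $1$. There is thus a natural homomorphism
$$e:\{X_i,S^0\}\to\mathcal E(X_i):=\operatorname{Ext}^{1,1}_{BP_*BP}\big(\widetilde{BP}_*X_i,BP_*\big),$$
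whose kernel consists of the maps of filtration at least $2$. Let $J:SO\to SG$ be the usual map.

*Claim: $eJ:[X_i,SO]\to\mathcal E(X_i)$ is onto.*

For an odd-dimensional sphere in place of $X_i$, this is Novikov's theorem that at odd primes the 1-line is the image of $J$ [R, §5.3]. We argue by induction on $i$. The cofibration $X_{i-1}\to X_i\to S^{2i+1}$ is short exact in $BP$-homology, so
$$\mathcal E(S^{2i+1})\to\mathcal E(X_i)\to\mathcal E(X_{i-1})$$
is exact. Also, $[X_i,SO]\to[X_{i-1},SO]$ is onto, since $\pi_{2i}(SO)_{(p)}=0$. By induction, any element of $\mathcal E(X_i)$ can therefore be changed by an element of the image of $eJ$ so that it comes from $\mathcal E(S^{2i+1})$. Novikov's theorem now proves the claim.

Choose $\gamma\in[X_{n-1},SO]$ with $e(J\gamma)=e(\alpha)$. Since $h$ is a map of spaces, $\gamma\circ h$ lies in $\pi_{2n}(SO)_{(p)}=0$. Hence
$$\beta_t=(\alpha-J\gamma)\circ h$$
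has filtration at least $2+1=3$. This contradicts (F4). ∎

## 5. Proof of Theorem A

Write $m=n_t+j-1$ with $1\le j\le p-2$. Put $l=n_t-1$ and $X=\mathbb{CP}^j$, so that $m=j+l$. There are finitely many values of $j$, so we may fix one. We use Serre's theorem that $(\pi^s_i)_{(p)}=0$ for $0<i<2p-3$.

**The fibrations.** The obstructions to extending the identity of $S^2=\mathbb{CP}^1$ to a stable map $X\to S^2$ lie in $\pi^s_{2i-3}$, for $2\le i\le j$. They vanish $p$-locally. Moreover,
$$\{\mathbb{RP}^{2j+1},S^2\}_{(p)}=(\pi^s_{2j-1})_{(p)}=0.$$
So for some $r\ge1$ there is a map $\delta:\Sigma^rX\to S^{r+2}$ such that $\delta\circ\Sigma^rq$ is null-homotopic and the degree $u_1$ of $\delta$ on the bottom cell is prime to $p$.

Take $K=\Sigma^rK_0$, $d$ and $f$ from Proposition 3.2, and set
$$g=f\circ(\delta\wedge1_{K_0}):X\wedge K\to B\mathcal D_d.$$
This map satisfies the hypothesis of Theorem 2.1 and does not depend on $t$. For large $t$, that theorem provides a bundle $Y$ of rank $2l-d=N$.

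The obstructions to extending the identity of the bottom cell $S^N$ to a map $\operatorname{Th}(Y)\to S^N$ lie in $\pi^s_{2i-1}$, for $1\le i\le j$. They also vanish $p$-locally. So there is a map $\tau:\operatorname{Th}(Y)\to S^N$ whose degree $u_2$ on the bottom cell is prime to $p$.

For $a\in\mathbb Z$, apply Theorem 2.1 with $\psi=(a\kappa_t)\circ\tau$. We obtain a great circle fibration $S^{2m+1}\to M_a$.

**Their normal invariants.** The Alexander trick gives a topological trivialisation of $\mathcal W\to Y$ that is standard outside a compact set. This yields a homeomorphism $h_a:M_a\to\mathbb{CP}^m$. Its smoothing class in $[\mathbb{CP}^m,Top/O]$ is the difference of the two stable vector bundle structures on the topological tangent bundle [KS]. The image of this class in $[\mathbb{CP}^m,G/O]$ is the normal invariant $\eta_a$.

The map $h_a$ is the identity near $\mathbb P(0\oplus\mathbb C^l)$ and is fibrewise over $Y$ elsewhere. So the difference of structures is the difference between the vertical tangent bundles of $\mathcal W\to Y$ and $W\to Y$. It is therefore compatible with restriction to $Y|_{\mathbb{CP}^1}$. Thus the restriction of $\eta_a$ to
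$$\mathbb P(\mathbb C^2\oplus\mathbb C^l)=\mathbb{CP}^{n_t}$$
is the normal invariant of the manifold $M_a'$ obtained by the same replacement over $\mathbb{CP}^1$.

Over $\mathbb{CP}^1=S^2$, the classifying map $\gamma_\psi$ factors as
$$\operatorname{Th}(Y|_{S^2})\longrightarrow S^2\wedge S^N\xrightarrow{\ 1\wedge a\kappa_t\ }S^2\wedge K\xrightarrow{\ u_1f\ }B\mathcal D_d.$$
The first map is $y\mapsto b\wedge\tau(y)$ and has degree $\pm u_2$. So the bundle is trivialised outside a disc $D^{N+2}$, and over that disc it is glued in by $\pm au_1u_2\,[f\circ\Sigma^2\kappa_t]$. By the definition of $\lambda$, regluing $D^{N+2}\times[-1,1]^d$ in this way gives
$$M_a'=\mathbb{CP}^{n_t}\,\#\,(\pm au_1u_2\,\theta_t).$$
By Proposition 3.2,
$$\eta_a|_{\mathbb{CP}^{n_t}}=a\,u'\,c^*\bar\beta_t, \tag{4}$$
where $u'$ is prime to $p$ and independent of $a$.

**Distinguishing the bases.** Every self-homotopy equivalence of $\mathbb{CP}^m$ is homotopic to the identity or to complex conjugation, because homotopy classes of self-maps are determined by their effect on $H^2$. Both are diffeomorphisms. So if $M_a$ and $M_{a'}$ are diffeomorphic, then $\eta_{a'}$ equals $\eta_a$ or its pullback by conjugation.

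Conjugation preserves $\mathbb{CP}^{n_t}$ and changes $c^*\bar\beta_t$ at most by a sign. By (4) and Proposition 4.1, $a'\equiv\pm a\pmod p$. Hence $M_0,\dots,M_{(p-1)/2}$ are pairwise non-diffeomorphic. ∎

## 6. Proof of Theorem B

**Components.** The base of a great circle fibration is an embedded submanifold of the Grassmannian of oriented 2-planes [GWY]. The base of a sufficiently close fibration projects onto it, through a tubular neighbourhood, by a local diffeomorphism. Both bases are closed and simply connected, so this projection is a diffeomorphism. Thus the diffeomorphism type of the base is constant on each component of the space of fibrations.

**Density.** Let $A_p$ be the set of $m$ satisfying the congruence in Theorem A. It has density $\delta_p=(p-2)/(p^2-1)$. It suffices to show that finite unions of sets $A_p$ with $p\ge\max(5,2C)$ have densities arbitrarily close to $1$.

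For integers $2\le a<b$, put $g(a,b)=\gcd(a^2-1,b^2-1)$. Call $b$ *bad* if $g=g(a,b)>b^{5/3}$ for some such $a$. In that case $b^2-1=kg$ and $a^2-1=k'g$ with $1\le k'<k<b^{1/3}$, and
$$\frac{a^2}{b^2}-\frac{k'}k=\frac{1-k'/k}{b^2}.$$
For fixed $k$ and $k'$, the fraction $a/b$ therefore determines $b$, and
$$0<a/b-\sqrt{k'/k}<\sqrt k/b^2.$$
Distinct fractions with denominators in $[x,2x]$ differ by at least $1/(4x^2)$. So each pair $(k,k')$ accounts for at most $4\sqrt k+1$ bad integers in $[x,2x]$, and there are $O(x^{5/6})$ in total. Hence the bad integers have a convergent sum of reciprocals.

Let $\mathcal P$ be the set of primes $p\ge\max(5,2C)$ that are not bad. Then $\sum_{p\in\mathcal P}\delta_p=\infty$.

For any $\varepsilon>0$, the number $b^2-1$ has $O(b^\varepsilon)$ divisors $e$. For each of them, the congruence $a^2\equiv1\pmod e$ has $O(b^\varepsilon)$ solution classes, and every solution $a\ge2$ exceeds $\sqrt e$. So if $b$ is not bad,
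$$\sum_{2\le a<b}\frac{g(a,b)}a\ \le\sum_{\substack{e\mid b^2-1\\ e\le b^{5/3}}}O(b^\varepsilon)\,\big(\sqrt e+1+\log b\big)=O(b^{9/10}). \tag{5}$$

For $p<p'$, the Chinese remainder theorem gives
$$\operatorname{dens}(A_p\cap A_{p'})\le\delta_p\delta_{p'}+\delta_p\,\frac{g(p,p')}{p'^2-1}.$$
By (5), the last terms have a finite sum over all $p<p'$ in $\mathcal P$.

Take a finite set $\mathcal Q\subset\mathcal P$. The periodic function $m\mapsto\#\{p\in\mathcal Q:m\in A_p\}$ has mean $\sigma=\sum_{p\in\mathcal Q}\delta_p$ and variance at most $\sigma+O(1)$. By Chebyshev's inequality, it vanishes on a set of density at most $(\sigma+O(1))/\sigma^2$. This tends to $0$ as $\mathcal Q$ exhausts $\mathcal P$. ∎

## 7. Proof of Theorem C

**Part 1.** Let $\pi:\mathbb R^n\to U$ be the fibration. For a fibre $P$, let $v(P)$ be its point nearest the origin, and put $\varrho=|v|^2$. This smooth function on $U$ is proper, since $\{\varrho\le r^2\}$ is the image of a closed ball.

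Suppose $v=v(P)\ne0$. Then $\varrho(\pi(sv))\le s^2|v|^2$ for all $s$, with equality at $s=1$. So the left side has derivative $2|v|^2\ne0$ at $s=1$, and $P$ is not a critical point.

Near the fibre $P_0$ through the origin, parametrise $U$ by $y\in P_0^\perp$. Then $\varrho=|y|^2+O(|y|^4)$. Thus $\varrho$ is a proper Morse function whose only critical point is a minimum, and $U$ is diffeomorphic to $\mathbb R^{n-k}$. The section $v$ makes $\pi$ a vector bundle, which is trivial because $U$ is contractible. So every such fibration is equivalent to $\mathbb R^{n-k}\times\mathbb R^k\to\mathbb R^{n-k}$.

**Part 2.** Let $u$ be a unit vector and let $B\in\operatorname{End}(u^\perp)$ have no real eigenvalue. The lines
$$t\mapsto tu+(1+tB)y,\qquad y\in u^\perp,$$
form a nondegenerate fibration $L(u,B)$. Its direction at the point $tu+y$ is $u+B(1+tB)^{-1}y$. The central projections of Hopf fibrations are exactly the $L(u,B)$ for which $B$ is an orthogonal complex structure.

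Let $V$ be the unit field of a nondegenerate fibration, and put $u=V(0)$. Write $V=V^\parallel+V^\perp$ according to $\mathbb Ru\oplus u^\perp$. For $0\le s\le1$, let $V_s(tu+y)$ be the normalisation of
$$V^\parallel(tu+sy)+\int_0^1 (DV^\perp)_{tu+\tau sy}(y)\,d\tau.$$
This depends continuously on $(V,s)$, and $V_1=V$.

For $s>0$ the integral equals $V^\perp(tu+sy)/s$. So $V_s$ defines the image of the given fibration under the linear map $tu+y\mapsto tu+y/s$. This image is again nondegenerate.

For $s=0$ the expression is $u+B(t)y$, where $B(t)=DV_{tu}|_{u^\perp}$. Differentiating $DV(V)=0$ gives $B'(t)=-B(t)^2$. Hence
$$B(t)\,(1+tB(0))=B(0).$$
By nondegeneracy $B(0)$ is invertible, so this identity shows that it has no real eigenvalue. Therefore $V_0$ defines $L(u,B(0))$. The homotopy fixes every $L(u,B)$, so it is a deformation retraction onto these fibrations.

Finally, retract $B$ to a complex structure $J$ by (1). Put $S=J^{T}J$. Since $SJ=JS^{-1}$, the operators $JS^{-s/2}$, $0\le s\le1$, are complex structures. The last one is orthogonal, and the path is constant when $J$ is already orthogonal. Both retractions commute with isometries, so they are continuous in $(u,B)$. ∎
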